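\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\bC}{{\bf C}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bN}{{\bf N}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cP}{{\cal P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\Res}{{\rm Res}}

\title{K\"ahler--Einstein metrics on hypersurfaces\\ of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This paper starts from Donaldson's work \cite{D1}, \cite{D2} on canonical
metrics and projective embeddings. In \cite{D2} a metric of constant scalar
curvature is given. It yields balanced embeddings, these bound a determinant
functional $\cL$ on the spaces of holomorphic sections, and in the limit one
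obtains a bound on the Mabuchi functional. General theorems in the opposite
direction have since been proved, first for Fano manifolds \cite{CDS},
\cite{T3} and then for all polarisations \cite{CC}, \cite{BoJ}, \cite{DZ},
\cite{Tr}. They reduce existence to an inequality involving all powers of the
line bundle, but they do not say how to verify it on a given manifold. The
standard test case is a smooth hypersurface. Its defining embedding is stable
for a classical reason, the non-vanishing of the discriminant, and a
well-known conjecture (see \cite{AZ1}, \cite{AZ2}) asserts that it always has a
K\"ahler--Einstein metric. We prove this conjecture, in each degree, for all but
finitely many dimensions, by estimating the determinants directly.

For the precise statement, let $X\subset\bP^{n+1}$ be a smooth complex
hypersurface of degree $d\leq n+1$, so that $-K_X=\cO(n+2-d)$. Let $E$ be a
prime divisor on a smooth birational model of $X$, with valuation
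$v={\rm ord}_E$ and log discrepancy $A>0$. Put $R_k=H^0(X,\cO(k))$, and let
$\cL_k$ be the maximum of $\sum v(s_i)$ over all bases $(s_i)$ of $R_k$. Up to
sign this is the logarithm of the determinant of the norm $e^{-v}$, so it is
the non-Archimedean counterpart of Donaldson's $\cL$. The limit
$$ S=\lim_{k\to\infty}\frac{\cL_k}{k\dim R_k} $$
exists \cite{FO}, \cite{BlJ}. By the criterion of Fujita \cite{F1} and Li
\cite{Li}, $X$ is K-stable if
\begin{equation} A>(n+2-d)\,S \label{goal}\end{equation}
for every $E$. It then has a K\"ahler--Einstein metric, by \cite{CDS},
\cite{T3}.

\begin{thm}
Let $d\geq3$ and $n\geq72\,d^6$. Then every smooth hypersurface of degree $d$
in $\bP^{n+1}$ is K-stable, and so admits a K\"ahler--Einstein metric.
\end{thm}

These hypersurfaces have finite automorphism groups, so the results of
\cite{D1}, \cite{D2} apply to all of them: the embeddings by $\cO(k)$ can be
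balanced for large $k$, and the balanced metrics converge to the
K\"ahler--Einstein metric. The conjecture was known for Fermat hypersurfaces,
and hence for general ones (\cite{T2}, \cite{AGP}, \cite{Z}). For {\it all}
smooth hypersurfaces it was proved by Fujita \cite{F2} when the index $n+2-d$
is $1$, and by Abban and Zhuang when the index is $2$ \cite{AZ1} or is at most
$n^{1/3}$ \cite{AZ2}. Cubics of dimension $2$, $3$ and $4$ are treated in
\cite{T1}, \cite{LX}, \cite{Liu}. For a fixed degree these results cover
finitely many dimensions. Spotti and Sun \cite{SS} reduced the case of cubics
of any dimension to a gap property for volumes of singularities, by an argument
which does not extend to higher degree. Theorem 1 does not settle the whole
conjecture: we prove nothing in the range between $n\geq72d^6$ and that of
\cite{AZ2}.

It may help to describe the idea informally. Over a valued field, $v$ is
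represented by a polydisc in $X$ with a generic centre $x$. The number $A$
measures the volume of the polydisc and $S$ measures its transfinite diameter,
so (\ref{goal}) is an inequality of isoperimetric type. There is very little
room in it. For the blow-up of an Eckardt point on a Fermat hypersurface we
have $A=n$ and $(n+1)S=n+d-1$, and the ratio of the two sides is
$1+O(d^2/n^2)$. On projective space the corresponding inequality follows from
Cauchy's estimates for the leading Taylor coefficients of polynomials at $x$.
On $X$ the same method gives correction terms, which involve the homogeneous
parts $F_2,\dots,F_d$ of the equation at $x$. We need to know that these forms
are not too small, even modulo a few forms of lower degree. For $F_d$ the
discriminant gives information of this kind, and differentiation with respect
to $x$ transfers it to the other $F_j$. Both steps lose something when the
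polydisc is curved inside $X$. However, curvature also increases the
transfinite diameter, and in large dimension this gain outweighs the losses.

The proof has two parts. In the first (Section 2) we bound $S$ in terms of $A$,
the forms $F_j$ and the curvature; the outcome is Theorem 2. We use the
hypertangent divisors of Pukhlikov \cite{P} and the Chebyshev transform of Witt
Nystr\"om \cite{WN}, and as in \cite{D2} the decisive step is a convexity
argument. In the second part (Section 3) we estimate the terms in Theorem 2.
Here we use a version, with an error term, of the rank of a form introduced by
Schmidt \cite{Sch}, called strength in \cite{AH}. Taylor expansion at a smooth
point is a known way of bounding this rank (see \cite{Sch}, \cite{KLP}), and
the differentiation of $F_j$ to obtain $F_{j+1}$ is borrowed from projective
differential geometry, as in \cite{La}.

\section{}

We fix $X$ and $E$ as above, with $d\geq3$. In this section we only need
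$n\geq6d$.

All our valued fields contain $\bC$, with the trivial valuation. We write $v$
for the valuation and $\cO$ for the valuation ring. For a vector, polynomial or
power series, $v$ denotes the infimum of the valuations of the coefficients.
Applied to polynomials in new variables, this rule defines a {\it Gauss
extension} of the field. A derivation $\partial$ is called {\it monotone} if
$v(\partial g)\geq v(g)$ for all $g$. A monotone derivation stays monotone on a
Gauss extension, with the new variables treated as constants, and the
derivatives with respect to those variables are also monotone. Monotonicity is
preserved under algebraic extensions (\cite{ADH}, Chapter 6). The reason is
that in residue characteristic zero a finite extension of a complete field is a
tower of unramified and radical extensions.

Choose an affine chart $\bC^{n+1}$ which meets the centre of $E$, and let $f$
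be the equation of $X$ in this chart. If $\cP_k$ is the space of polynomials of
degree at most $k$ then $R_k=\cP_k/f\cP_{k-d}$. Let $t_1,\dots,t_n$ be local
coordinates at a general point of $E$, with $E=\{t_1=0\}$. The derivations
$$ \partial_1=t_1\frac{\partial}{\partial t_1}\ ,\qquad
   \partial_i=\frac{\partial}{\partial t_i}\quad(i\geq2) $$
of $\bC(X)$ commute and are monotone. Extend them, and $v$, to the algebraic
closure $K_0$ of $\bC(X)$. The coordinate functions define a point
$x\in\cO^{n+1}$ of $X$, and the vectors $x_i=\partial_ix$ form a basis of the
tangent space at $x$. Expand $f$ into homogeneous parts at $x$, and put
$$ f(x+w)=f_1(w)+\dots+f_d(w)\ ,\qquad F_j(a)=f_j\Big(\sum a_ix_i\Big). $$
Thus $F_j$ is a form of degree $j$ in $a=(a_1,\dots,a_n)$, and $F_1=0$. Let
$\nu\in K_0^{n+1}$ be any vector with $f_1(\nu)\neq0$. The Poincar\'e residue
$\det(\,\cdot\,,\nu)/f_1(\nu)$ generates $K_X$ on our chart, so the definition
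of the log discrepancy gives
\begin{equation} v(\det(x_1,\dots,x_n,\nu))=A+v(f_1(\nu)). \label{det}
\end{equation}
Let $D=\sum a_i\partial_i$, acting on the coefficients of polynomials in $a$.
Differentiating $f(x)=0$ twice we get
\begin{equation} D^2x=-\frac{2F_2(a)}{f_1(\nu)}\,\nu+\sum_k\Gamma^k(a)\,x_k,
\label{gauss}\end{equation}
where $\Gamma=(\Gamma^1,\dots,\Gamma^n)$ is a vector of quadratic forms. This
is the curvature referred to in the Introduction. A change of $\nu$ alters it
by a multiple of $F_2$.

Put $p=2d$. Take linear forms $\lambda_1,\dots,\lambda_p$ and quadratic forms
$G_1,\dots,G_p$ in $a$ whose coefficients are independent variables. Let $K_i$
be the algebraic closure of the Gauss extension of $K_0$ by the coefficients of
$\lambda_l,G_l$ for $l\leq i$, with compatible valuations, and let $K=K_p$. All
these fields have value group $\bQ$. We set
$$ Q_i=\tfrac12\lambda_i(\Gamma)+G_i\ ,\qquad
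 (h_1,\dots,h_r)=(F_2,Q_1,\dots,Q_p,F_3,\dots,F_d), $$
so $r=p+d-1$, and the degrees $e_i$ of the $h_i$ are non-decreasing. For
$0\leq i\leq r$ consider the cone
$$ V_i=\{\lambda_1=\dots=\lambda_p=h_1=\dots=h_i=0\}\subset K^n. $$

Each $V_i$ is an integral complete intersection. To see this, note that
$F_2=\dots=F_d=0$ defines the scheme $Y\subset\bP^{n-1}$ of lines on $X$
through $x$. Since $x$ is generic these lines are free, so $Y$ is smooth of
codimension $d-1$ (\cite{Ko}, II.3 and V.4). The singular locus of the complete
intersection $F_2=\dots=F_j=0$ misses $Y$, and so has dimension less than
$d-j$. This complete intersection is therefore normal and connected, hence
integral. The coefficients of the $\lambda_i$ and $Q_i$ are algebraically
independent over $K_0$, so by Bertini's theorem it remains integral when we
impose any of these further equations.

In general, let $V\subset K^n$ be an integral complete intersection of forms
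$g_1,\dots,g_c$. By a {\it distinguished point} of $V$ over $K$ we mean a zero
$b$ of the $g_i$, with coordinates in the valuation ring of some extension of
$K$, whose residue $\bar b$ has transcendence degree $n-c$ over the residue
field $\bar K$. Such a point is a generic point of $V$. (These points make up
the Shilov boundary of the unit ball in $V$.) The same definition, and the next
lemma, apply over each $K_i$.

\begin{lem}
{\rm (i)} Up to isomorphism $V$ has finitely many distinguished points. There
is a constant $C$ such that every form $G$ is congruent modulo
$(g_1,\dots,g_c)$ to a form of valuation at least $\min_bv(G(b))-C$.

{\rm (ii)} Let $b$ be a distinguished point, and let $\fj$ be the ideal
generated by the homogeneous parts of the polynomials $g_i(b+a)$. Let
$P\in K(a)$ be regular at $b$. Then each homogeneous part of the power series
$P(b+a)$ is congruent modulo $\fj$ to a form of valuation at least $v(P(b))$.
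\end{lem}

For (i), the image of $\cO[a]$ in $K[V]$ is a free $\cO$-module in each degree,
so its reduction has dimension $n-c$. By Noether normalisation and Nakayama's
lemma this image is finite over $\cO[\xi]$, for suitable linear forms
$\xi_1,\dots,\xi_{n-c}$ with coefficients in $\cO$. So the distinguished points
correspond to the extensions to $K(V)$ of the Gauss valuation on $K(\xi)$. The
Cohen--Macaulay ring $K[V]$ has a homogeneous basis $(\eta_\mu)$ over $K[\xi]$.
If $(\eta_\mu^*)$ is the dual basis of $K(V)$ for the trace form, then
$G=\sum{\rm Tr}(G\eta^*_\mu)\eta_\mu$ in $K[V]$, and this gives the required
form.

For (ii), number the coordinates so that $\bar b_1,\dots,\bar b_{n-c}$ are
algebraically independent. Then $K(b)$ is algebraic over a Gauss extension of
$K$, and the derivations $\partial/\partial b_i$, for $i\leq n-c$, are
monotone. So the Taylor series $\hat P(a_1,\dots,a_{n-c})$ of $P|_V$ at $b$ has
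valuation at least $v(P(b))$. The difference $P(b+a)-\hat P$ vanishes on the
formal germ of $V$ at the smooth point $b$, so it lies in the ideal of power
series generated by the $g_i(b+a)$. Now take homogeneous parts.

\medskip

Let $u_i\in\bQ$ be the maximum of $v(h_i(b))$ over the distinguished points $b$
of $V_{i-1}$. The rest of this section is devoted to the following estimate.

\begin{thm}
With this notation,
$$ (n+1)\,S\ \leq\ A+\sum_{i=1}^r\frac{u_i}{e_i(e_i-1)}. $$
\end{thm}

For the proof we change the coordinates $a$, and correspondingly the basis
$(x_i)$, by an element of $GL(n,\cO)$ so that $\lambda_i=a_i$. Write
$a''=(a_1,\dots,a_p)$ and $a'=(a_{p+1},\dots,a_n)$. Until the end of the
section we restrict the $h_i$ to $a''=0$, and regard them as a regular sequence
in $K[a']$. The letter $C$ denotes constants which may depend on $E$, but not
on the degree of the forms considered.

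Choose a smooth point of the projective variety $\bP(V_r)$, local coordinates
there, and a linear form which does not vanish at the point. To a non-zero form
on $V_r$ we attach the pair $\beta$ consisting of its degree and the
lexicographically first exponent in its local expansion. These pairs form
Okounkov's semigroup $\Sigma$. For $\beta\in\Sigma$ choose a form
$b_\beta\in K[a']$ which realises $\beta$ with leading coefficient $1$. The
products $h^\alpha b_\beta$, for $\alpha\in\bN^r$, are a basis of $K[a']$. A
form is {\it monic of exponent} $(\alpha,\beta)$ if the lexicographically first
term of its expansion in this basis is $h^\alpha b_\beta$. Define
$$ c(\alpha,\beta)=\max\{v(G):G\mbox{ monic of exponent }(\alpha,\beta)\}\ ,
\qquad \tilde c=c-\sum\alpha_iu_i. $$
Products of monic forms are monic, so these functions are superadditive. By
Gram--Schmidt orthogonalisation, monic forms $P_1,\dots,P_N$ with distinct
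exponents satisfy
\begin{equation} v(P_1\wedge\dots\wedge P_N)\leq\sum c(\alpha,\beta),
\label{wedge}\end{equation}
where we sum over their exponents. Equality holds if they are a basis of the
forms of some degree.

Let $\pi_j\alpha$ be obtained from $\alpha$ by setting the first $j$ entries to
zero. We claim that
\begin{equation}
\tilde c(\pi_j\alpha,\beta)-C|\alpha-\pi_j\alpha|\ \leq\ \tilde c(\alpha,\beta)
\ \leq\ \tilde c(\pi_j\alpha,\beta)+C. \label{face}\end{equation}
The first inequality comes from multiplying by powers of the $h_i$. For the
second, let $G$ be monic of exponent $(\pi_{i-1}\alpha,\beta)$. On $V_{i-1}$ we
have $G=h_i^{\alpha_i}G'$, where $G'$ is monic of exponent
$(\pi_i\alpha,\beta)$. At each distinguished point of $V_{i-1}$ we have
$v(G'(b))\geq v(G)-\alpha_iu_i$. By Lemma 1(i) we can choose $G'$ with
$v(G')\geq v(G)-\alpha_iu_i-C$. Applying this for $i=1,\dots,j$ gives the
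claim.

Cauchy's estimates at the chosen point give $c(0,\beta)\leq C\deg\beta$. With
(\ref{face}), this shows that $\tilde c$ has a linear upper bound. We can
therefore use the following facts from \cite{LM}, \cite{WN}. The semigroup
$\bN^r\times\Sigma$ contains all sufficiently large lattice points in any
closed subcone of the interior of the cone that it generates. On this open
cone $k^{-1}\tilde c(k\,\cdot)$ converges locally uniformly to a finite concave
function $\psi$, the Chebyshev transform.

\begin{lem}
Let $\rho_1\geq\dots\geq\rho_r\geq1$ and write
$\rho\alpha=(\rho_i\alpha_i)$. Then
$\psi(\rho\alpha,\beta)\leq\psi(\alpha,\beta)$.
\end{lem}

To see this, let $\zeta$ be a supergradient of $\psi(\,\cdot\,,\beta)$ at
$\alpha$. For $0<t<1$ put $\alpha(t)=\pi_j\alpha+t(\alpha-\pi_j\alpha)$. The
two inequalities in (\ref{face}), followed by concavity, give
$$ \psi(\alpha,\beta)-Ct|\alpha|\ \leq\ \psi(\alpha(t),\beta)\ \leq\
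 \psi(\alpha,\beta)-(1-t)\sum_{i\leq j}\zeta_i\alpha_i. $$
Letting $t\to0$ we see that $\sum_{i\leq j}\zeta_i\alpha_i\leq0$ for every $j$.
Summation by parts gives $\sum(\rho_i-1)\zeta_i\alpha_i\leq0$, and this sum is
an upper bound for $\psi(\rho\alpha,\beta)-\psi(\alpha,\beta)$.

\medskip

Next we construct a basis of $R_k\otimes K$. Let $\ell_1,\dots,\ell_n$ be the
affine functions on $K^{n+1}$ which give the components along $x_1,\dots,x_n$
of the displacement $w$ from $x$, in the basis $(x_1,\dots,x_n,\nu)$. Split
them into $\ell''$ and $\ell'$ as before. Put
$$ z_j=f_1(w)+\dots+f_{j-1}(w)\quad(2\leq j\leq d+1)\ ,\qquad
   y_i=\ell_i-Q_i(\ell')\quad(1\leq i\leq p). $$
Thus $z_{d+1}=f$, and $(\ell,z_2)$ is a system of affine coordinates. By
(\ref{det}) its Jacobian with respect to the standard coordinates has valuation
$-A$. We consider all products
$$ \Pi=b_\beta(\ell')\cdot\big(\mbox{a monomial in }
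 z_2,\dots,z_{d+1},\ \ell_1,\dots,\ell_p,\ y_1,\dots,y_p\big). $$
Let $\alpha\in\bN^r$ record the exponents in $\Pi$ of
$$ z_2,\ \ell_1,\dots,\ell_p,\ z_3,\dots,z_d, $$
which have degrees $e_i-1$. Let $\alpha^*\in\bN^r$ record the exponents of
$$ z_3,\ y_1,\dots,y_p,\ z_4,\dots,z_{d+1}, $$
which have degrees $e_i$. We take leading terms of the $\Pi$ in two different
ways.

First give $\ell'$ weight $1$, and give $\ell''$ and $z_2$ weight $1/2$. The
part of {\it highest} weight of $z_{j+1}$ is $F_j(\ell')$ for $j\geq2$, and
that of $y_i$ is $-Q_i(\ell')$. So the highest part of $\Pi$ is
$\pm(h^{\alpha^*}b_\beta)(\ell')$ times a monomial in $\ell'',z_2$, and each
such expression occurs exactly once. It follows that the $\Pi$ of degree at
most $k$ form a basis of $\cP_k\otimes K$, related to the basis of their
highest parts by a unitriangular matrix. By the case of equality in
(\ref{wedge}), the determinant of this basis with respect to a $\bC$-basis of
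$\cP_k$ has valuation
\begin{equation}
\sum_{\deg\Pi\leq k}c(\alpha^*,\beta)\ -\ \frac{k\dim\cP_k}{n+2}\,A.
\label{top}\end{equation}
Those $\Pi$ which do not contain the factor $z_{d+1}$ give a basis of
$R_k\otimes K$. Let $\Delta_k$ be the valuation of its determinant with respect
to a $\bC$-basis of $R_k$. Filtering $\cP_k$ by powers of $f$, we see that
(\ref{top}) is equal to $\sum_{l\geq0}\Delta_{k-ld}$.

For the second kind of leading term we use the Taylor homomorphism
$\exp D:\bC(X)\to K[[a]]$, followed by the substitution
$a_i\mapsto a_i+G_i(0,a')$ for $i\leq p$. Call the composite $\Phi$. Since the
$\partial_i$ are monotone, $v(\Phi s)\geq v(s)$. Extend $\Phi$ linearly to
$R_k\otimes K$. Now give $a'$ weight $1$ and $a''$ weight $5/2$. By
(\ref{gauss}),
$$ \Phi\ell'=a'+(\mbox{weight}\geq2)\ ,\qquad
 \Phi\ell_i=Q_i(a')+a_i+(\mbox{weight}\geq3)\quad(i\leq p). $$
So the parts of {\it lowest} weight of $\Phi\ell_i$ and $\Phi y_i$ are
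$Q_i(a')$ and $a_i$ respectively. On $X$ we have $z_j=-(f_j+\dots+f_d)$, so the
lowest part of $\Phi z_j$ is $-F_j(a')$ for $j\leq d$. Hence, for $\Pi$ in our
basis of $R_k\otimes K$, the lowest part of $\Phi\Pi$ is
$\pm h^\alpha b_\beta$ times a monomial in $a''$, and these expressions are all
different.

Form the exterior product of these series $\Phi\Pi$. Comparison with a
$\bC$-basis of $R_k$ which realises $\cL_k$ shows that it has valuation at
least $\cL_k+\Delta_k$. On the other hand, passing to lowest parts does not
decrease the valuation, because the product of the lowest parts is the lowest
part of the product. So by (\ref{wedge}), $\cL_k+\Delta_k$ is at most the sum
of $c(\alpha,\beta)$ over our basis. Adding these inequalities for
$k,k-d,k-2d,\dots$ and using (\ref{top}), we obtain
\begin{equation}
\sum_{l\geq0}\cL_{k-ld}\ \leq\ \frac{k\dim\cP_k}{n+2}\,A+
\sum_{\deg\Pi\leq k}\big(c(\alpha,\beta)-c(\alpha^*,\beta)\big).
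\label{sum}\end{equation}

To finish the proof of Theorem 2, divide (\ref{sum}) by $k\dim\cP_k$ and let
$k\to\infty$. The left hand side tends to $(n+1)S/(n+2)$. Represent $\Pi$ by
the point $\beta/k$ together with $r+p+1$ numbers $\chi_j$, which are the
exponents in its monomial factor, multiplied by the corresponding degrees and
divided by $k$. These points become equidistributed in the $(n+1)$-dimensional
body
$$ \Big\{(\beta,\chi):\ \beta\in{\rm Cone}(\Sigma),\ \chi_j\geq0,\
\deg\beta+\sum\chi_j\leq1\Big\}. $$
Each $\chi_j$ has mean $1/(n+2)$ on this body. So the terms
$u_i(\alpha_i-\alpha^*_i)$ contribute
$$ \frac1{n+2}\sum u_i\Big(\frac1{e_i-1}-\frac1{e_i}\Big) $$
to the limit. It remains to show that the upper limit of the average of
$k^{-1}(\tilde c(\alpha,\beta)-\tilde c(\alpha^*,\beta))$ is not positive. This
quantity is uniformly bounded above, by (\ref{face}) with $j=r$. So the upper
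limit is at most the mean over the body of
$\psi(\alpha,\beta)-\psi(\alpha^*,\beta)$, which is a bounded function by
(\ref{face}). For fixed $\beta$ the body is symmetric in the $\chi_j$, so
$\alpha$ has the same distribution as $\rho\alpha^*$, where
$\rho_i=e_i/(e_i-1)$. These numbers are non-increasing, and Lemma 2 shows that
the mean is not positive, as required.

\section{}

We now estimate the numbers $u_i$, assuming that $n\geq72d^6$. We return to the
original coordinates $a$, and write $m=n+2$. If $P$ is a form and $\fa$ is a
homogeneous ideal in $K[a]$, the notation $v(P\bmod\fa)\geq t$ means that $P$
is congruent modulo $\fa$ to a form of valuation at least $t$.

Let $\sigma$ be the supremum of the numbers $t$ such that
$v(F_d\bmod\fa)\geq t$ for some ideal $\fa$ generated by at most $2d^3-2$ forms
with degrees between $1$ and $d-1$. We will use Lemma 1(ii) to produce ideals
of this kind. That lemma gives generators over an extension of $K$, but this
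causes no difficulty. By Robinson's theorem \cite{R}, a finite system of
equations and inequalities of valuations over the algebraically closed,
non-trivially valued field $K$ has a solution in $K$ if it has one in a valued
extension. So we can always find generators over $K$, of the same degrees, for
which the required congruences hold.

Put $s=v(F_2)$, and from now on scale $\nu$ so that $v(f_1(\nu))=s$. Then the
quadratic form $q=-2F_2/f_1(\nu)$ in (\ref{gauss}) has valuation $0$. It has
rank at least $3$, since it is irreducible. Diagonalise it over $\cO$, and let
$\tau\geq0$ be the third smallest valuation of a diagonal entry. Let
$$ {\bf f}(t,a,y)=t^df\Big(x+t^{-1}\Big(\sum a_ix_i+y\nu\Big)\Big)\ ,\qquad
M=v({\bf f}). $$
This form is obtained from the homogeneous equation of $X$ by a linear
substitution, whose determinant has valuation $A+s$ by (\ref{det}). The
discriminant $\Res(\nabla{\bf f})$, the resultant of the $m$ partial
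derivatives, is an invariant of degree $m(d-1)^{m-1}$. For the original
equation it is a non-zero complex number, since $X$ is smooth. So
\begin{equation} v(\Res(\nabla{\bf f}))=d(d-1)^{m-1}(A+s). \label{disc}
\end{equation}

\begin{lem}
For any such choice of $\nu$,
$$ (m-4d^4)\,\sigma+4d^4M\leq d(A+s). $$
In particular $\sigma$ is finite.
\end{lem}

Since ${\bf f}\equiv F_d$ modulo $(t,y)$, we can write ${\bf f}=G+H$ with
$v(H)\geq M$ and $v(H)$ as close as we like to $\sigma$, where $G$ is a sum of
at most $2d^3$ products of two forms of positive degree. Then $v(G)\geq M$. The
partial derivatives of $G$ lie in an ideal $(g_1,\dots,g_c)$ with $c\leq4d^3$
and $1\leq\delta_i=\deg g_i\leq d-1$. We claim that the polynomial
$\Res(\nabla G+T\nabla H)$ vanishes at $T=0$ to order at least
$(d-1)^{m-1}(m-4d^4)$. The coefficient of $T^e$ has degree $e$ in $H$ and the
complementary degree in $G$, so the lemma follows from this claim and
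(\ref{disc}).

To prove the claim, write the components of $\nabla G+T\nabla H$ as
$P_l=\sum_ig_iB_{il}+TH_l$. Introduce new variables $\eta_1,\dots,\eta_c$ and
put
$$ P'_l=\sum_i\eta_i^{\delta_i}B_{il}+H_l\ ,\qquad
   U_i=T\eta_i^{\delta_i}-g_i. $$
Then $TP'_l\equiv P_l$ modulo the $U_i$. We use the homogeneity of the
resultant, its invariance under elementary transformations, and Laplace's
formula for a system in which $m$ of the forms involve only $m$ of the
variables (\cite{J}, Section 5). With $\delta=\prod\delta_i$, these give
$$ \Res(P',U)=\pm\,\Res(P)^{\delta}\,T^{-\delta N}\ ,\qquad
 N=(d-1)^{m-1}\Big(m-(d-1)\sum\delta_i^{-1}\Big). $$
The left hand side is a polynomial in $T$, and the claim follows.

\medskip

We turn to the quadrics $Q_i$. Put $\gamma_i=-u_{1+i}$ for $1\leq i\leq p$, and
$$ \gamma=\gamma_1\ ,\qquad\epsilon=\min_i\gamma_i. $$

\begin{lem}
{\rm (i)} We have $\epsilon\geq0$, and the cone $\{F_2=0\}$ has a distinguished
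point $b$ over $K_0$ with $v(b\wedge\Gamma(b))\geq-\gamma$.

{\rm (ii)} There is an ideal $\fc$ containing $F_2$, generated by at most
$6d+1$ linear and quadratic forms, such that
$v(\Gamma^k\bmod\fc)\geq-\epsilon$ for all $k$.
\end{lem}

Let $1\leq i\leq p$, and let $b$ be a distinguished point of $V_i$, so that
$\bar b$ has transcendence degree $n-p-i$ over $\bar K$. The point $b$ lies on
the cone
$$ W_i=\{\lambda_1=\dots=\lambda_{i-1}=F_2=Q_1=\dots=Q_{i-1}=0\}, $$
which is an integral complete intersection of dimension $n-2i+1$, defined over
$K_{i-1}$. The residues of the coefficients of $\lambda_l,G_l$, for $l\geq i$,
are algebraically independent over $\bar K_{i-1}$. Over $\bar K_{i-1}(\bar b)$
they satisfy the $p-i+1$ independent linear relations
$\bar\lambda_l(\bar b)=0$. Hence $\bar b$ has transcendence degree at least
$(n-p-i)+(p-i+1)=\dim W_i$ over $\bar K_{i-1}$, and equality must hold. So $b$
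is a distinguished point of $W_i$ over $K_{i-1}$. Moreover those residues
satisfy no further relations over the residue field of $K_{i-1}(b)$, which is
algebraic over $\bar K_{i-1}(\bar b)$. Some coordinate of $b$, say $b_1$, is a
unit. Since $\lambda_i(b)=0$,
$$ Q_i(b)=\frac12\sum_{k\geq2}\lambda_{ik}
\Big(\Gamma^k(b)-\frac{b_k}{b_1}\Gamma^1(b)\Big)+G_i(b), $$
and by the independence just established there is no cancellation in this sum.
Thus
$$ v(Q_i(b))=\min\{0,\ v(b\wedge\Gamma(b))\}. $$
This shows that $\gamma_i\geq0$, and the case $i=1$ gives (i).

For (ii), choose $i$ and $b$ with $v(Q_i(b))=-\epsilon$. Put
$\omega=\Gamma^1/a_1$, and apply Lemma 1(ii) to the cone $W_i$ and the
functions $\Gamma^k-a_k\omega$. The quadratic part of the expansion of this
function at $b$ is
$$ \Gamma^k(a)-a_k\omega_1(a)-b_k\omega_2(a), $$
where $\omega_1,\omega_2$ are the linear and quadratic parts of $\omega(b+a)$.
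The ideal $\fj$ of Lemma 1 has $3i-1$ generators, one of which is $F_2$. We can
therefore take $\fc=\fj+(\omega_1,\omega_2)$.

\medskip

The next lemma compares the different forms $F_j$.

\begin{lem}
Let $2\leq j\leq d$. Suppose that $v(F_j\bmod\fj)\geq t$, where $\fj$ is
generated by $N$ forms with degrees between $1$ and $j-1$, and that
$$ (d-j+1)N+(d-j)(6d+1)\leq2d^3-2. $$
Then $t\leq\sigma+(d-j)\epsilon$.
\end{lem}

Consider the derivation
$$ \tilde D=D-\sum_k\Gamma^k\frac{\partial}{\partial a_k} $$
of $K[a]$, which raises degrees by one. The form $l!\,F_l$ is the $l$th
derivative of $f$ at $x$, evaluated on $(Dx,\dots,Dx)$. Applying $D$ and using
(\ref{gauss}), we find that
$$ \tilde DF_l\equiv(l+1)F_{l+1}\pmod{F_2}. $$
By monotonicity and Lemma 4(ii), every form $H$ satisfies
$v(\tilde DH\bmod\fc)\geq v(H)-\epsilon$. For $l\geq j$ let $\fa_l$ be the
ideal generated by the forms $\tilde D^eg$, where either $g$ is one of the
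generators of $\fj$ and $0\leq e\leq l-j$, or $g$ is one of the generators of
$\fc$ and $0\leq e<l-j$. Then $\fa_{l+1}$ contains $\fc$ and $\tilde D\fa_l$.
It follows by induction that
$$ v(F_l\bmod\fa_l)\geq t-(l-j)\epsilon. $$
The ideal $\fa_d$ has at most $2d^3-2$ generators, all of degree less than $d$,
so the lemma follows from the definition of $\sigma$.

\medskip

The gain described in the Introduction is measured by the number
$$ \Theta=\sigma-s+\gamma+d\epsilon. $$
By the definition of $\tau$, we can apply Lemma 5 with $j=2$, $N=2$ and
$t=s+\tau$. This gives $s+\tau\leq\sigma+(d-2)\epsilon$. Since
$0\leq\epsilon\leq\gamma$, we deduce that
\begin{equation}
\Theta\geq\gamma+\tau\geq0\ ,\qquad -d\,\Theta\leq\sigma-s\leq\Theta.
\label{theta}\end{equation}

\begin{prop}
We have
$$ (n+1)S\leq A+\Big(1-\frac1d\Big)\sigma-\frac12\Theta. $$
\end{prop}

Since the residues of the $\lambda_i$ are generic, $u_1=s$. The quadrics $Q_i$
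contribute $-\frac12\sum\gamma_i$ to the sum in Theorem 2, and
$\sum\gamma_i\geq\gamma+(2d-1)\epsilon$. Suppose now that $h_i=F_j$ with
$j\geq3$. Apply Lemma 1(ii) to $P=F_j$, at a distinguished point $b$ of
$V_{i-1}$ where $v(F_j(b))=u_i$. The part of degree $j$ of $F_j(b+a)$ is
$F_j(a)$. So $v(F_j\bmod\fj)\geq u_i$, where $\fj$ is generated by
$$ N=3p+\big(2+\dots+(j-1)\big)\leq6d+\tfrac12d(d-1)-1 $$
forms of degree less than $j$. The hypothesis of Lemma 5 holds, because
$$ (d-2)(N+6d+1)\leq\tfrac12d(d-2)(d+23)\leq2d^3-2. $$
Hence $u_i\leq\sigma+(d-3)\epsilon$. As
$\sum_{j=3}^d\frac1{j(j-1)}=\frac12-\frac1d$, Theorem 2 gives
$$ (n+1)S\leq A+\frac s2-\frac{\gamma+(2d-1)\epsilon}2
+\Big(\frac12-\frac1d\Big)\sigma+\frac{(d-3)\epsilon}2, $$
which implies the proposition.

\medskip

To make use of Lemma 3 we must bound $\sigma-M$ in terms of $\Theta$, with a
constant independent of $n$. For this we choose $\nu$ so that the frame
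$(x_1,\dots,x_n,\nu)$ varies slowly. Put $\kappa=9(\gamma+\tau)$, and choose
$\varpi\in K_0$ with $v(\varpi)=\kappa$.

\begin{lem}
After adding a tangent vector to $\nu$, the $\cO$-module $\Lambda$ spanned by
$x_1,\dots,x_n,\nu$ satisfies $\varpi\,\partial_i\Lambda\subset\Lambda$ for all
$i$.
\end{lem}

We work over $K_0$. Let $b$ be the point given by Lemma 4(i). The first step is
to show that every cubic form $P$ satisfies
\begin{equation} v(P\bmod q)\geq v(P(b))-3\tau. \label{cubic}\end{equation}
After a change of coordinates in $GL(n,\cO)$ we have
$$ q=a_+a_-+q'(a_3,\dots,a_n)\ ,\qquad a_\pm=a_1\pm ca_2, $$
with $0\leq2v(c)\leq v(q')=\tau$. The residue $\bar b_1$ is algebraic over the
others, so $\bar b_2,\dots,\bar b_n$ are independent. Hence $v(b_+b_-)=\tau$
and $v(b_+-b_-)=v(c)$. It follows that both of $v(b_\pm)$ lie in $[0,\tau]$ and
that one of them, say $v(b_+)$, is equal to $v(c)$. The identity
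$$ 2b_2=\frac{b_+}c+\frac{q'(b)}{c^2}\,\frac c{b_+} $$
shows that the residues of $b_+/c,b_3,\dots,b_n$ are independent. Modulo $q$ we
can write $P$ as a sum of terms $P_l(a_3,\dots,a_n)\,a_\pm^{|l|}$ for
$-3\leq l\leq3$, where the sign is that of $l$. Substituting $b_-=-q'(b)/b_+$
expresses $P(b)$ as a Laurent polynomial in $b_+$, in which there is no
cancellation. So $v(P_l)\geq v(P(b))-3\tau$ for each $l$, which proves
(\ref{cubic}).

Apply (\ref{cubic}) to the components of $a\wedge\Gamma$. Let ${\cal B}_j$ be
the part of degree $j$ of $\cO[a]/(q)$, and consider the Koszul complex of free
$\cO$-modules
$$ 0\to{\cal B}_1\to{\cal B}_2\otimes\cO^n\to
{\cal B}_3\otimes{\textstyle\bigwedge^2}\cO^n, $$
where the maps are exterior multiplication by $a$. It is exact after reduction
to the residue field, since a hypersurface ring in $n$ variables has depth
$n-1$. So the image of the first map has a complement on which the second map
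preserves valuations. It follows that
$$ \Gamma=2\mu(a)\,a+q(a)\,w+\Gamma'\ ,\qquad v(\Gamma')\geq-\gamma-3\tau, $$
for a linear form $\mu$ and a vector $w$. We remove the middle term by adding
$\sum w_kx_k$ to $\nu$. In index notation we now have
$$ \partial_ix_j=q_{ij}\nu+\sum_k\Gamma^k_{ij}x_k\ ,\qquad
\partial_i\nu=\theta_i\nu+\sum_kB^k_ix_k, $$
where $\Gamma^k_{ij}=\mu_i\delta^k_j+\mu_j\delta^k_i+\Gamma'^k_{ij}$, and the
second equation defines $\theta$ and $B$.

We bound $\mu,\theta$ and $B$ by means of the Gauss--Codazzi equations, which
express the symmetry of $\partial_l\partial_ix_j$ in $i$ and $l$. Note first
that if a covector $\omega$ satisfies
$v(q_{ij}\omega_l-q_{lj}\omega_i)\geq t$ for all $i,j,l$, then
$v(\omega)\geq t-\tau$. This is clear when $q$ is diagonal. The component of
$\partial_l\partial_ix_j$ along $\nu$ is
$$ \partial_lq_{ij}+q_{ij}\theta_l+\sum_k\Gamma^k_{ij}q_{kl}. $$
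Its symmetry gives the condition above for $\omega=\theta-\mu$, with
$t=-\gamma-3\tau$. So $v(\theta-\mu)\geq-\gamma-4\tau$. The logarithmic
derivative of $\det(x_1,\dots,x_n,\nu)$ along $\partial_i$ is
$(n+1)\mu_i+\theta_i+\sum_k\Gamma'^k_{ik}$, and it lies in $\cO$ by
monotonicity. It follows that $\mu,\theta$ and $\Gamma$ all have valuation at
least $-\gamma-4\tau$. Finally, the component of $\partial_l\partial_ix_j$
along $x_k$ is
$$ q_{ij}B^k_l+\partial_l\Gamma^k_{ij}+\sum_e\Gamma^e_{ij}\Gamma^k_{le}, $$
and its symmetry gives $v(B)\geq-2\gamma-9\tau$. All these bounds are at least
$-\kappa$, and the lemma is proved.

\begin{prop}
For this choice of $\nu$ we have $\sigma-M\leq(9d^2-8d)\,\Theta$.
\end{prop}

Let $T_j$ be the $j$th derivative of $f$ at $x$, a symmetric multilinear form,
and let $M_j$ be its least valuation on vectors in $\Lambda$. Then $M_1=s$ and
$M=\min_jM_j$. By Lemma 6 and the Leibniz rule,
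$\partial^\alpha x\in\varpi^{1-|\alpha|}\Lambda$ for $|\alpha|\geq1$, and
$\partial^\alpha T_j$ has valuation at least $M_j-|\alpha|\kappa$ on $\Lambda$.
Now $T_{j+1}(x_k,\,\cdot\,)=\partial_kT_j$. So all the components of $T_{j+1}$
in our frame have valuation at least $M_j-\kappa$, with the possible exception
of $T_{j+1}(\nu,\dots,\nu)$.

To estimate this last component, for $1\leq j<d$, we may assume that it is not
zero. Put
$$ g(\xi,y)=f\Big(x+\varpi\Big(\sum\xi_ix_i+y\nu\Big)\Big). $$
In the coordinates $(\xi,y)$ the series $\exp(\varpi D)x$ has coefficients in
$\cO$, and its linear part is $(a,0)$. Inverting the series $\xi(a)$, we see
that $X$ is given near $x$ by $y=\phi(\xi)$, where $\phi\in\cO[[\xi]]$ vanishes
to second order. Let $c_j(\xi)=(\partial_y^jg)(\xi,\phi(\xi))$. In terms of $a$
this series is $\varpi^j(\exp(\varpi D)T_j)(\nu,\dots,\nu)$, so
$$ v(c_j)\geq M_j+j\kappa. $$
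Set $\zeta=c_1(0)/c_{j+1}(0)$. Then the $y$-derivative of
$g-\zeta\,\partial_y^jg$ vanishes at the origin, and so
$$ g-\zeta\,\partial_y^jg=-\zeta\,c_j(\xi)+(y-\phi(\xi))\,H(\xi,y) $$
for a power series $H$ with $H(0)=0$. Put $y=0$ and take the terms of degree
$d$. On the left we get $\varpi^dF_d(\xi)$, since $\partial_y^jg$ has degree
less than $d$. The last term on the right gives an element of the ideal
generated by the homogeneous parts $\phi_2,\dots,\phi_{d-1}$ of $\phi$. So by
the definition of $\sigma$,
$$ \sigma+d\kappa\ \geq\ v(\zeta)+v(c_j)\ \geq\
s-v(T_{j+1}(\nu,\dots,\nu))+M_j. $$
Combining the two estimates, and using (\ref{theta}), we get
$$ M_{j+1}\geq M_j-\max\{\kappa,\ \sigma-s+d\kappa\}\geq M_j-(9d+1)\Theta. $$
Hence $\sigma-M\leq\sigma-s+(d-1)(9d+1)\Theta\leq(9d^2-8d)\Theta$, as required.

\medskip

We can now complete the proof of Theorem 1. By Lemma 3, Proposition 2 and
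(\ref{theta}),
\begin{equation}
(m-d)\,\sigma\ \leq\ dA+d(s-\sigma)+4d^4(\sigma-M)\ \leq\ dA+36d^6\,\Theta.
\label{last}\end{equation}
Substituting this in Proposition 1 gives
$$ (n+1)S\ \leq\ \frac{n+1}{n+2-d}\,A-
\Big(\frac12-\frac{36d^5(d-1)}{n+2-d}\Big)\Theta. $$
The expression in brackets is positive when $n\geq72d^6$. So (\ref{goal}) holds
unless $\Theta=0$ and there is equality in (\ref{last}).

Suppose that we are in this last case. Then $\sigma=s$ by (\ref{theta}), and
$M=s$ by Proposition 2, since $M\leq M_1=s$. Equality in (\ref{last}) says that
$ms=d(A+s)$. So the form ${\bf f}/f_1(\nu)$ has coefficients in $\cO$, and by
(\ref{disc}) its discriminant is a unit. It therefore defines a smooth
hypersurface over $\cO$, as does the original equation of $X$. Since $d\geq3$,
the projective linear group acts properly on the space of smooth hypersurfaces
(\cite{GIT}, Proposition 4.2 and Corollary 2.5). Hence the substitution which
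relates the two equations is a scalar multiple of an element of $GL(m,\cO)$.
Its first column is $(1,x)$, so the scalar is a unit and $A+s=0$. Then $ms=0$
and so $A=0$, which is a contradiction. Thus (\ref{goal}) holds for every $E$,
and Theorem 1 is proved.

\medskip

{\bf Remark.} Theorem 2 only requires $n$ to be linear in $d$. The power $d^6$
is the product of the factor $d^4$ in Lemma 3 and the factor $d^2$ in
Proposition 2, and there is no reason to think that either is sharp. On the
other hand, the method needs room for the auxiliary forms $\lambda_i$ and
$Q_i$, in addition to $F_2,\dots,F_d$. So a further idea would be needed to
reach degrees close to $n$.

\end{document}
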